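# Two-dimensional ideal fluids without shortest paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct area-preserving diffeomorphisms of surfaces that are isotopic to the identity but are not joined to it by any shortest path for the kinetic energy metric. This answers the variational two-point problem of two-dimensional hydrodynamics in the negative. For every Sobolev class there is an example on a Euclidean domain with analytic boundary. There are $C^\infty$ examples on the disc and on the torus with suitable smooth metrics. In each case, minimizing sequences converge, up to sign, to a steady Euler flow of infinite enstrophy.

## 1. The problem and the result

Let $M$ be a compact oriented Riemannian surface, possibly with boundary, with area form $\mu$. For $s>2$, let $\mathcal D^s_\mu(M)$ be the group of area-preserving diffeomorphisms of class $H^s$. Arnold [1] showed that its geodesics for the $L^2$ metric are the solutions of Euler's equation. The *variational two-point problem* asks whether every element of the identity component is joined to the identity by a minimizing path.

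We use the time interval $[0,\pi]$ and write $\iint$ for integration over $[0,\pi]\times M$. A time-dependent vector field $v$ is *admissible for $\varphi$* if it is divergence free, tangent to $\partial M$, belongs to $L^1_tC^1_x\cap L^2_tL^2_x$, and its flow satisfies $\gamma_0=\mathrm{id}$ and $\gamma_\pi=\varphi$. This includes the velocity of every $H^1$ curve in $\mathcal D^s_\mu$ from $\mathrm{id}$ to $\varphi$. The action is
$$\mathcal A(v)=\tfrac12\iint|v|^2 .$$

### Previous results

- Ebin and Marsden [6] proved that $H^s$-close configurations are joined by geodesics. Brenier [2] gave a pressure criterion under which smooth Euler flows minimize for short times.
- Shnirelman [13] showed in 1985 that shortest paths need not exist in the three-dimensional cube. His argument uses the third dimension. His two-dimensional examples [14] of maps at infinite distance from the identity are not regular up to the boundary.
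- Minimizers exist among Brenier's generalized flows [2]. These can be approximated by smooth flows in dimension at least three [14], but not in general in dimension two.
- In dimension two, Euler's equation is globally well posed, and on closed surfaces the exponential map is Fredholm [7]. Khesin, Misiołek and Shnirelman list the variational two-point problem for compact surfaces as open [9, §5.2, Problem 8(ii)].
- Drivas, Heslin and Misiołek [4] call it the strong hydrodynamical Hopf–Rinow problem. In October 2026 they solved it near the identity on flat tori, and gave an equivalent criterion for the global problem on the flat two-torus.

To my knowledge, no counterexample was known on any surface.

### The new result

**Theorem.** *There are pairs $(M,\varphi)$ of each of the following kinds such that $\varphi$ lies in the identity component of $\mathcal D^s_\mu(M)$, but no path from $\mathrm{id}$ to $\varphi$ minimizes action or length.*

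**(A)** *The exponent $s>2$ is prescribed. $M$ is a closed Jordan domain in the Euclidean plane with real-analytic boundary, and $\varphi\in C^k(M)$ for a prescribed integer $k\ge s$.*

**(B)** *$M$ is a centrally symmetric disc with a $C^\infty$ metric, and $\varphi=-\mathrm{id}$. The example works for all $s$.*

**(C)** *$M$ is the torus with a $C^\infty$ metric that is flat outside a disc, and $\varphi$ is a $C^\infty$ Hamiltonian diffeomorphism. The example works for all $s$.*

*More precisely, in each case there is a continuous steady weak solution $u$ of Euler's equation, smooth except at one interior point $o$, whose vorticity is not in $L^2$. It has the following two properties.*

1. *There are $C^1$ curves in $\mathcal D^s_\mu(M)$ from $\mathrm{id}$ to $\varphi$, smooth in cases (B) and (C), whose velocities converge uniformly to $u$.*
2. *There is a continuous function $W>0$ on $M\setminus\{o\}$ such that every $v$ admissible for $\varphi$ satisfies*
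$$\mathcal A(v)\ \ge\ \mathcal A(u)+\min_\pm\iint W\,|{\pm v}-u|^2. \tag{1}$$

These two properties imply the nonexistence statement. They show that the infimum of the action is $\mathcal A(u)$. An admissible field attaining it would equal $\pm u$, which is not $C^1$. The statement for length follows by reparametrizing at constant speed. They also show that minimizing sequences converge, up to sign, to $u$ in $L^2$: (1) gives weak convergence, and the norms converge.

The theorem does not decide the problem for the flat torus or the round disc. Nor does it exclude a non-minimizing geodesic from $\mathrm{id}$ to $\varphi$.

### Method

As in Mumford and Michor [11], who build on Oseledets [12], we describe a fluid by its *momentum one-form* $m$. It is transported by the flow, it matters only up to exact forms, and the metric enters only through the relation between $m$ and the velocity.

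We use this form in three ways. We construct a flow whose momentum is smooth in auxiliary coordinates, although its velocity is singular in physical space. In (B) and (C), we choose the momentum first and then define the metric from it. Finally, we split
$$m=\Pi\,dx+\beta\,y\,dx+df .$$
The first term satisfies a sharp inequality along each particle path. The second gives the Calabi invariant. The third contributes nothing.

Comparing actions particle by particle is Brenier's method [2]. Eliashberg and Ratiu [8] used the Calabi invariant to bound lengths from below. Using horizontal velocity as a coordinate is familiar from hydrostatic flows; compare [3].

## 2. A singular steady flow

### 2.1 Profiles

Let $(x,q)$ be coordinates near $0\in\mathbb R^2$, and put $r^2=x^2+q^2$. A *profile* is a smooth function $E(x,q)$, even in each variable, with
$$E=\tfrac12r^2+O(r^4),\qquad \rho:=E_q/q=1+O(r^4).$$
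Define
$$Y=\int_0^q2E\rho\,dq,\qquad V=qY_x-2EE_x,\qquad \psi=E^2. \tag{2}$$
Since $qY_q=2EE_q$, we have $V_q=Y_x$. Also
$$Y=x^2q+\tfrac13q^3+O(r^5),\qquad V=xq^2-x^3+O(r^5). \tag{3}$$

Let $\Omega$ be the small convex disc $\{E\le e_0\}$. We will decrease $e_0$ finitely many times. Since $Y_q>0$ off the origin, the map
$$(x,q)\longmapsto(x,y)=(x,Y(x,q))$$
is an odd homeomorphism of $\Omega$ onto a closed Jordan domain $D$. It is a diffeomorphism off the origin $o$, so $\partial D$ is smooth. We use it to identify points of $\Omega$ and $D$. Smoothness *on $\Omega$* refers to $(x,q)$, and smoothness *on $D$* refers to $(x,y)$. We orient $D$ by
$$\mu=dy\wedge dx=2E\rho\,dq\wedge dx.$$

**Lemma 1.** *If $f$ is smooth on $\Omega$ and $f=O(r^n)$ with $n>3k$, then $f\in C^k(D)$.*

*Proof.* The coordinate derivatives on $D$ are $Y_q^{-1}\partial_q$ and $\partial_x-Y_xY_q^{-1}\partial_q$, and $Y_q$ is comparable to $r^2$. So the derivatives of order $j$ are $O(r^{n-3j})$. For $j\le k$ they tend to zero at $o$. ∎

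On $D$ consider the continuous vector field $u=(q,V)$. By (2), $d\psi=q\,dy-V\,dx$, that is, $\iota_u\mu=-d\psi$. Thus $u$ is divergence free and tangent to $\partial D$. It is not $C^1$, because $q\sim(3y)^{1/3}$ on the line $x=0$.

On $\Omega$, however, $u$ is the smooth field
$$u=\rho^{-1}(E_q\,\partial_x-E_x\,\partial_q). \tag{4}$$
Its flow $\Phi_t$ preserves $\mu$. The orbit $\{E=e\}$ has period
$$T(e)=\frac d{de}\int_{\{E\le e\}}\rho\,dx\,dq. \tag{5}$$
By the Morse lemma, $T$ is smooth on $[0,e_0]$, and $T(0)=2\pi$. Since $u$ is odd and $E$ is even,
$$\Phi_{T(E(a))/2}(a)=-a. \tag{6}$$

Suppose $g$ is a smooth metric on $D$ with area form $\mu$, and the momentum $m=g(u,\cdot)$ satisfies
$$dm=\rho\,dq\wedge dx. \tag{7}$$
Then $\iota_u\,dm=-dE$, so $\mathcal L_um$ is exact. This is the steady Euler equation, with pressure $E-\frac12|u|^2$. It holds weakly across $o$ because velocity and pressure are continuous. The vorticity is $dm/\mu=1/(2E)$, and
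$$\int_D(2E)^{-2}\mu=\int_\Omega\frac{\rho}{2E}\,dx\,dq=\infty .$$

For the Euclidean metric $g_0$, the momentum is $m_0=q\,dx+V\,dy$, and
$$dm_0=(1+Y_x^2-2E\rho V_x)\,dq\wedge dx. \tag{8}$$

### 2.2 The Euclidean model

Let $P(x)=\frac12x^2+O(x^4)$ be an even polynomial. The Cauchy–Kovalevskaya theorem gives a unique analytic solution near the origin of
$$E_q=q\rho,\qquad Y_q=2E\rho,\qquad V_q=Y_x,\qquad\text{where }\ \rho=\frac{1+Y_x^2}{1+2EV_x}, \tag{9}$$
with $(E,Y,V)=(P,0,-2PP')$ on $q=0$.

The problem is invariant under $(x,V)\mapsto(-x,-V)$ and under $(q,Y)\mapsto(-q,-Y)$. Hence $E$ is even in each variable. Integrating (9) gives $E=O(r^2)$ and $Y,V=O(r^3)$. Therefore $\rho=1+O(r^4)$, and $E$ is a profile. The functions $V$ and $qY_x-2EE_x$ have the same initial value and the same $q$-derivative, so (2) holds. By (8) and (9), the Euclidean momentum satisfies (7).

**Lemma 2.** *Let $j\ge1$. Adding $cx^{2j+2}$ to $P$ changes $E$ by $O(r^{2j+2})$. It changes $T(e)$ by $-c\,b_je^j+O(e^{j+1})$, where $b_j>0$ depends only on $j$.*

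*Proof.* Write $\Delta$ for the difference between the two solutions. Suppose $\Delta E=O(r^n)$ and $\Delta Y,\Delta V=O(r^{n+1})$. This holds for $n=2$. Then (9) gives
$$\Delta\rho=O(r^{n+2}),\qquad \Delta E=cx^{2j+2}+O(r^{n+4}).$$
Integrating the equations for $Y$ and $V$, we recover the hypothesis with $n$ replaced by $\min(n+4,2j+2)$. After finitely many steps,
$$\Delta E=cx^{2j+2}+O(r^{2j+6}),\qquad\Delta\rho=O(r^{2j+4}).$$
In polar coordinates, the integral in (5) therefore changes by
$$-c\,(2e)^{j+1}\int_0^{2\pi}\cos^{2j+2}\theta\,d\theta+O(e^{j+2}).$$
This change is a smooth function of $e$, so we may differentiate the expansion. ∎

We can thus prescribe the Taylor coefficients of $T-2\pi$ one at a time.

**Model A.** Given $k$, put $N=2k+2$ and choose $P$ so that
$$T(e)=2\pi+e^N+O(e^{N+1}).$$
Take $g=g_0$, and take $e_0$ so small that $T$ is increasing. The boundary of $D$ is analytic.

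### 2.3 A model with constant period

In this subsection, a function is *flat* if it vanishes to infinite order at the origin.

Use Lemma 2 to cancel the coefficients of $T-2\pi$ successively. The Taylor series of the resulting profiles stabilize in each degree. By Borel's lemma and symmetrization, some smooth profile $E$ has the limiting series. For this profile, both $T-2\pi$ and
$$\varepsilon:=\rho-(1+Y_x^2-2E\rho V_x)$$
are flat. Indeed, each of their Taylor coefficients depends on only finitely many coefficients of $E$.

We can make $T$ exactly constant. Put $\tilde q=q\,T(E)/2\pi$. This is a flat perturbation of $q$ with the same parities. So $E$, as a function of $(x,\tilde q)$, is a profile with the same Taylor series. Its field (4) is determined by the conditions that it preserves $E$ and has $\dot x=\tilde q$. That field is therefore $\frac{T(E)}{2\pi}u$, which has period $2\pi$. We use this new profile, redefine all associated objects, and drop the tilde. The function $\varepsilon$ is still flat.

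Now set
$$m=m_0+\Big(\int_0^q\varepsilon\,dq\Big)dx.$$
By (8), $m$ satisfies (7). Wherever $m(u)>0$, the formula
$$g=\frac{m\otimes m+\iota_u\mu\otimes\iota_u\mu}{m(u)} \tag{10}$$
defines a metric with area form $\mu$ and $g(u,\cdot)=m$. With $m_0$ in place of $m$, it gives $g_0$.

By (3), $m_0(u)=q^2+V^2\ge cr^6$, while $m-m_0$ is flat. So $m(u)>0$ on a small punctured disc, and the coefficients of $g-g_0$ in the basis $dx,dy$ are flat smooth functions on $\Omega$. By Lemma 1, $g$ extends to a smooth metric on $D$.

This is **Model B**. In both models, $m$ is smooth on $\Omega$, (7) holds, $T$ is nondecreasing, and $|dx|_g^2=1+O(r^4)$.

## 3. The endpoint map and its approximating paths

Put $\varphi=\Phi_\pi$. In Model B, $\varphi=-\mathrm{id}$ by (6). In general, split $u$ into two commuting divergence-free fields:
$$u=\tilde u+w,\qquad \tilde u=\frac{T(E)}{2\pi}\,u .$$
In Model B, $w=0$. In Model A, the components of $w$ are $O(r^{2N+1})$, so $w\in C^{k+1}(D)$ by Lemma 1. Let $\Psi_t$ be the flow of $w$. By (6),
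$$\varphi=\Psi_\pi\circ(-\mathrm{id}).$$
Thus $\varphi$ is a $C^{k+1}$ diffeomorphism of $D$, although $u$ is singular.

**Lemma 3.** *There are smooth divergence-free fields $u^\delta$ on $D$ whose time-$\pi$ map is $-\mathrm{id}$, which equal $\tilde u$ on $\{E\ge3\delta^2\}$, and which converge uniformly to $\tilde u$ as $\delta\to0$.*

*Proof.* Fix a smooth radial cutoff $\eta$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put
$$Y^\delta=Y+c\,\delta^2q\,\eta(x/\delta,q/\delta).$$
For a small fixed $c>0$ and all small $\delta$, the derivative $Y^\delta_q$ is positive on $\Omega$ and comparable to $\delta^2$ on $\{r\le3\delta\}$. So $Z^\delta=(x,Y^\delta)$ is an odd diffeomorphism $\Omega\to D$, with derivative bounded uniformly in $\delta$.

The field $(Y_q^\delta)^{-1}(E_q\partial_x-E_x\partial_q)$ preserves $(Z^\delta)^*\mu$. It has the smooth period function
$$T^\delta(e)=\frac d{de}\int_{\{E\le e\}}Y_q^\delta\,dx\,dq.$$
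Multiply this field by $T^\delta(E)/2\pi$ and push it forward by $Z^\delta$. The result $u^\delta$ is smooth, odd and divergence free, and its nonconstant orbits have period $2\pi$. Hence its time-$\pi$ map is $-\mathrm{id}$.

On $\{E\ge3\delta^2\}$ we have $Y^\delta=Y$, so $u^\delta=\tilde u$. On the remaining set, $T^\delta$ and $Y_q^\delta$ are both comparable to $\delta^2$. There both $u^\delta$ and $\tilde u$ are $O(\delta)$. ∎

The path $\Psi_t\circ\exp(tu^\delta)$ joins $\mathrm{id}$ to $\varphi$. It is a $C^1$ curve of $C^k$ area-preserving diffeomorphisms, and it is smooth in Model B. Its velocity $w+(\Psi_t)_*u^\delta$ converges uniformly to $w+\tilde u=u$. This proves property 1 in cases (A) and (B), with $M=D$.

## 4. A sharp inequality for one particle

Fix $\beta\in(0,1]$. In either model, define
$$\Pi=\int_0^q\rho\,(1-2\beta E)\,dq,\qquad K=E-\beta E^2,\qquad\kappa=1-\tfrac\beta8r^2.$$
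The function $\Pi$ is even in $x$ and odd in $q$. We have
$$d(\Pi\,dx)=dm-\beta\mu,\qquad K_q=q\,\Pi_q. \tag{11}$$
Since $\Pi_q=1-\beta r^2+O(r^4)$, we may choose $e_0$, depending on $\beta$, so small that on $\Omega$
$$0<\Pi_q\le1-\tfrac\beta2r^2,\qquad 0<\kappa\,|dx|_g^2\le1-\tfrac\beta{16}r^2. \tag{12}$$
For $(x,q)\in\Omega$ and $\xi\in\mathbb R$, put
$$L(x,q,\xi)=\tfrac12\kappa\,(\xi-q)^2+\Pi\,\xi-K.$$

**Lemma 4.** *Let $(x(t),q(t))\in\Omega$ for $0\le t\le\pi$, with $x$ absolutely continuous and $q$ measurable. Suppose $x(0)$ and $x(\pi)$ are the $x$-coordinates of $a$ and $\Phi_\pi(a)$, for some $a\in\Omega$. Then*
$$\int_0^\pi L(x,q,\dot x)\,dt\ \ge\ \int_0^\pi(\Pi q-K)(\Phi_t a)\,dt .$$

*Proof. Step 1: a pointwise inequality.* We claim that if $(x,q)$ and $(x,q')$ lie in $\Omega$, then
$$L(x,q,\xi)\ge\Pi(x,q')\,\xi-K(x,q')\qquad\text{for all }\xi. \tag{13}$$
Suppress $x$. Write $\kappa=\kappa(q)$ and $\Delta=\Pi(q')-\Pi(q)$. The minimum over $\xi$ of the left side minus the right side is
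$$K(q')-K(q)-q\Delta-\frac{\Delta^2}{2\kappa}
=\int_q^{q'}\Big[(p-q)-\frac{\Pi(p)-\Pi(q)}\kappa\Big]\Pi_q(p)\,dp,$$
where we used (11). By (12), the mean of $\Pi_q$ between $q$ and $p$ is at most
$$1-\frac\beta2\Big(x^2+\frac{q^2+qp+p^2}3\Big)\le1-\frac\beta2\Big(x^2+\frac{q^2}4\Big)\le\kappa .$$
So the bracket has the sign of $p-q$, and the integral is nonnegative. This proves (13).

*Step 2: completing half a turn.* Put $e=E(a)$ and $\tau=T(e)/2\ge\pi$. Extend the path to $[0,\tau]$ by $\Phi_t(a)$ for $t>\pi$. Then $x$ is still absolutely continuous, and $x(\tau)=-x(0)$ by (6).

Let $\bar x=\max|x(t)|$ and $\bar e=E(\bar x,0)\le e_0$. The curve $\{E=\bar e\}$ consists of two graphs $q=\pm\bar q(x)$ over $[-\bar x,\bar x]$, with $\bar q\ge0$. Apply (13) with $q'=\pm\bar q(x(t))$, choosing the sign of $\dot x(t)$. This gives
$$\int_0^\tau L\,dt\ge\int_0^\tau\Pi(x,\bar q(x))\,|\dot x|\,dt-\tau(\bar e-\beta\bar e^2).$$
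The function $\Pi(x,\bar q(x))$ is even and nonnegative. The path goes from $x(0)$ to one of $\pm\bar x$, and then to $-x(0)$. So the integral on the right is at least
$$\int_{-\bar x}^{\bar x}\Pi(x,\bar q(x))\,dx=\frac12\int_{\{E\le\bar e\}}\Pi_q\,dx\,dq=\frac12\int_0^{\bar e}(1-2\beta p)\,T(p)\,dp .$$
Therefore
$$\int_0^\tau L\,dt\ \ge\ G(\bar e):=\frac12\int_0^{\bar e}(1-2\beta p)\big(T(p)-T(e)\big)\,dp .$$
Since $T$ is nondecreasing and $1-2\beta p>0$, we have $G(\bar e)\ge G(e)$.

Along the orbit $\Phi_t(a)$ itself, $\dot x=q$, and
$$\int_0^\tau(\Pi q-K)\,dt=\tfrac12\oint_{E=e}\Pi\,dx-\tau(e-\beta e^2)=G(e).$$
Subtracting the common contribution of $[\pi,\tau]$ proves the lemma. ∎

## 5. Proof of (A) and (B)

Take $\beta=1$. Let $v$ be admissible for $\varphi$ on $D$, with flow $\gamma_t$. Put
$$\mathcal C(v)=\iint y\,v_1 ,\qquad v_1=dx(v).$$
This is a form of the Calabi invariant. The next lemma handles all homotopy classes of paths at once.

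**Lemma 5.** $|\mathcal C(v)|\ge\mathcal C(u)$.

*Proof.* Write $v=(H_y,-H_x)$ with $H=0$ on $\partial D$. Put $\lambda=y\,dx$ and
$$S_v=\int_0^\pi(yv_1-H)\circ\gamma_t\,dt.$$
Since $\mathcal L_v\lambda=d(yv_1-H)$, we have $dS_v=\varphi^*\lambda-\lambda$. Since $\int_DyH_y=-\int_DH$, we have $\int_DS_v=2\,\mathcal C(v)$.

The same formulas hold for $u$ on the connected set $D\setminus\{o\}$. So $S_v-S_u$ is constant. At a boundary point, it equals the integral of $\lambda$ along a closed path in $\partial D$. It is therefore an integer multiple of the area $|D|$, and
$$\mathcal C(v)\in\mathcal C(u)+\tfrac12|D|^2\,\mathbb Z. \tag{14}$$

Let $J(e)$ be the $\mu$-area of $\{E\le e\}$. By (5), $J'(e)=2eT(e)\ge4\pi e$. For $u$ we have $H=E^2-e_0^2$, so
$$0<\mathcal C(u)=\pi\int_D(e_0^2-E^2)\,\mu=\pi\int_0^{e_0}2e\,J\,de\le\frac12\int_0^{e_0}JJ'\,de=\frac{|D|^2}4 .$$
Thus no element of the progression (14) has smaller absolute value than $\mathcal C(u)$. ∎

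Choose $\sigma=\pm1$ with $\sigma\,\mathcal C(v)\ge\mathcal C(u)$, and put $\zeta=\sigma v-u$.

For each $a\in D$, apply Lemma 4 to the path $(x,\sigma q)(\gamma_ta)$. Integrate over $a$ with respect to $\mu$. Both $\gamma_t$ and $\Phi_t$ preserve $\mu$, so the terms containing $K$ cancel. Using the parities in $q$, we obtain
$$\iint\big(\tfrac12\kappa\,\zeta_1^2+\Pi\,\zeta_1\big)\ge0. \tag{15}$$

By (11), $m=\Pi\,dx+\beta\lambda+df$ for a smooth function $f$ on $\Omega$. The coefficients of $df$ in the basis $dx,dy$ are continuous, so $f\in C^1(D)$ and $\int_Ddf(\zeta)\,\mu=0$. Hence
$$
\begin{aligned}
\mathcal A(v)-\mathcal A(u)&=\iint\big(\tfrac12|\zeta|^2+m(\zeta)\big)\\
&=\iint\big(\tfrac12|\zeta|^2+\Pi\,\zeta_1\big)+\beta\big(\sigma\,\mathcal C(v)-\mathcal C(u)\big)\\
&\ge\tfrac12\iint\big(|\zeta|^2-\kappa\,\zeta_1^2\big)\ \ge\ \frac\beta{32}\iint r^2|\zeta|^2 .
\end{aligned}
$$
The last line uses (15) and then (12). This proves (1) with $W=r^2/32$, and completes cases (A) and (B). ∎

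## 6. Proof of (C)

We insert Model B into $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, keeping the standard area form. We use three classical facts.

- Two area forms on a disc that have the same total area and agree near the boundary are related by a diffeomorphism equal to the identity near the boundary [10].
- The inclusion of the translations into the identity component of the smooth area-preserving group of $\mathbb T^2$ is a homotopy equivalence [5, 10]. In particular, a loop in this group is contractible if its particle paths lift to closed curves in $\mathbb R^2$.
- A smooth area-preserving map that is $C^1$-close to $\mathrm{id}$ is the endpoint of a smooth area-preserving isotopy that is $C^1$-close to $\mathrm{id}$ and has uniformly small velocity. One takes a segment in Weinstein's chart [15].

### 6.1 Construction

Near $0\in\mathbb T^2$, use the coordinates $I=|z|^2/2$ and $\theta=\arg z$, so that $\mu=dI\wedge d\theta$. Fix $b=1/200$. Fix a smooth function $\chi(I)\in[0,1]$ that equals $0$ for $I\le3b$ and $1$ for $I\ge4b$. We will choose three small parameters in this order: $\beta$, then $e_0$, then a collar width $\nu$. Put $\psi_0=e_0^2$.

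In Model B, $\Phi_t$ is a smooth circle action on $\Omega$. It is therefore a rotation in a suitable smooth chart near the origin, which we fix independently of $e_0$. Let $\theta$ be the angle in that chart. Then $u=\partial_\theta$ and $\mu=d\psi\wedge d\theta$.

By the first fact above, we can identify $D$ with $\{I\le\psi_0\}$ by an area-preserving diffeomorphism that sends $(\psi,\theta)$ to $(I,\theta)$ where $\psi\ge\psi_0/4$. On the *core* $\{I\le\psi_0/2\}$, we keep the velocity, momentum and metric of Model B.

**Velocity.** Outside the core put $u=\Lambda(I)\,\partial_\theta$, with $\Lambda$ smooth and chosen as follows:

- $\Lambda=1$ for $I\le2b$;
- on $[2b,3b]$, $\Lambda$ decreases to $\beta/2$, and it equals $\beta/2$ just below $3b$;
- $\Lambda=\frac\beta2(1-\chi^2)$ for $I\ge3b$.

Extend $u$ by zero to the rest of the torus.

**A map to the model.** Define $R:\mathbb T^2\to\Omega$ to be the identification above on the core. Outside the core, let $R$ be smooth and preserve $\theta$, with $\psi\circ R=h(I)$ chosen as follows:

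- on $[\psi_0/2,\psi_0/2+\nu]$, $h$ continues the function $I$ smoothly, and $h'$ decreases from $1$ to $0$;
- from there to $I=b$, $h$ is constant;
- on $[b,2b]$, the radius of $R$ in the rotation chart is multiplied by a fixed cutoff that decreases from $1$ to $0$;
- $R=0$ on the rest of the torus.

Then $h\le I$, and $R$ intertwines the flow of $u$ with the model flow.

**Momentum and metric.** For $\psi_0/2\le I\le3b$, put
$$\hat m=R^*m+\beta(I-h)\,d\theta .$$
We have $\hat m(u)>0$. Define the metric there by (10), using $\hat m$. It joins the metric of the core smoothly. Just below $I=3b$, it equals $2I\,d\theta^2+dI^2/(2I)$, which is the flat metric. We use the flat metric on
$$F=\mathbb T^2\setminus\{I<3b\}.$$
This gives a smooth metric $\hat g$ on $\mathbb T^2$ with area form $\mu$. We write $\hat m=\hat g(u,\cdot)$ everywhere. Outside the core, the vorticity is a function of $I$. So $u$ is a steady Euler flow.

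Let $\varphi$ be its time-$\pi$ map. It is smooth, since it is $-\mathrm{id}$ in the coordinates $(x,y)$ of the core. Lemma 3 gives smooth divergence-free fields $u^\delta$ that equal $u$ outside the core, converge uniformly to $u$, and have time-$\pi$ map $\varphi$. They are supported in a disc. This proves property 1 and shows that $\varphi$ is Hamiltonian.

### 6.2 The contribution of the core

Put $X=x\circ R$, which is a smooth function on $\mathbb T^2$, and $\hat\kappa=\kappa\circ R$. We claim that for small $e_0$ and $\nu$,
$$\hat\kappa\,|dX|_{\hat g}^2<1\qquad\text{off }o. \tag{16}$$
On the core, this follows from (12). On $\Omega\setminus\{0\}$, write $m=m_\theta\,d\theta+m_\psi\,d\psi$. For $\psi_0/2\le I\le b$, formula (10) gives
$$|dX|^2_{\hat g}=\frac{x_\theta^2}{A}+h'^2A\Big(x_\psi-\frac{x_\theta m_\psi}{A}\Big)^2,\qquad A=m_\theta+\beta(I-h).$$
Here model quantities are evaluated at $R$. With $h'=1$ and $A=m_\theta$, the same expression is $|dx|_g^2$. We check the remaining regions in turn.

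- In the collar, $0\le h'\le1$ and $0\le I-h\le\nu$. So $|dX|^2_{\hat g}\le|dx|_g^2\circ R+O(\nu)$, and (12) gives (16) for small $\nu$.
- Where $h$ is constant, $|dX|^2_{\hat g}\le x_\theta^2/m_\theta\le|dx|^2_g\circ R$.
- On $b\le I\le2b$, we have $R\to0$ in $C^1$ as $e_0\to0$. So $dX\to0$, while $\hat g$ tends to the nondegenerate metric $\beta I\,d\theta^2+dI^2/(\beta I)$.
- Elsewhere, $dX=0$.

This proves (16).

Let $v$ be admissible for $\varphi$, with flow $\gamma_t$, and put $\zeta=v-u$. Apply Lemma 4 to the paths $R(\gamma_ta)$ and integrate over $a$. Since $dX(u)=q\circ R$, we obtain, as in (15),
$$\iint\Big(\tfrac12\hat\kappa\,dX(\zeta)^2+(\Pi\circ R)\,dX(\zeta)\Big)\ge0. \tag{17}$$

Let $\alpha=(1-\chi^2)\,I\,d\theta$, extended by zero. By (11), the continuous form $\hat m-(\Pi\circ R)\,dX-\beta\alpha$ is closed. It vanishes outside the disc $\{I\le2b\}$. Hence
$$\hat m=(\Pi\circ R)\,dX+\beta\alpha+df,\qquad f\in C^1(\mathbb T^2). \tag{18}$$
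It remains to estimate $\iint\alpha(\zeta)$.

### 6.3 The Calabi term

It suffices to prove (1) for smooth $v$. Indeed, mollifying $v$ changes its endpoint by a $C^1$-small map, which the third classical fact lets us correct. The resulting smooth admissible fields converge to $v$ in $L^2$.

Define $Q(z)=\chi(I)\,z$ on $\{I\le4b\}$, and $Q=\mathrm{id}$ elsewhere. Then $DQ$ vanishes outside $F$, and
$$d\alpha=\mu-Q^*\mu.$$
Lift $Q$ and $\varphi$ to $\mathbb R^2$ so that they are the identity outside the lifted discs. Lift $\gamma_t$ starting from the identity. Then $\gamma_\pi=\varphi+\ell$ for some $\ell\in\mathbb Z^2$.

**Case $\ell\ne0$.** Since $Q-\mathrm{id}$ is periodic and $\varphi$ has mean displacement zero, $\iint DQ(v)=\ell$. The metric is flat on $F$, so $\mathcal A(v)\ge c_0$ for a constant $c_0>0$ that depends only on $Q$.

On the other hand, $|u|^2\le\max_\Omega m(u)+\beta$. For small $\beta$ and $e_0$ we therefore have $\mathcal A(v)\ge2\mathcal A(u)$. It follows that
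$$\mathcal A(v)-\mathcal A(u)\ge\tfrac13\big(\mathcal A(v)+\mathcal A(u)\big)\ge\tfrac1{12}\iint|\zeta|^2. \tag{19}$$

**Case $\ell=0$.** The maps $c_t=\exp(-tu^\delta)\circ\gamma_t$ form a contractible loop of area-preserving diffeomorphisms. Write $c(a)$ for the closed plane curve $t\mapsto c_t(a)$, and $\operatorname{Ar}$ for signed enclosed area.

The flow of $u^\delta$ preserves $d\alpha$ and is supported in a disc. So it preserves $\alpha$ up to exact forms, and these integrate to zero against divergence-free fields. The velocity field of $c_t$ is the pullback of $v-u^\delta$ by this flow. By Stokes' theorem,
$$\iint\alpha(v-u^\delta)=\int_{\mathbb T^2}\oint_{c(a)}\alpha\ da=\int_{\mathbb T^2}\big[\operatorname{Ar}(c(a))-\operatorname{Ar}(Qc(a))\big]\,da. \tag{20}$$

Let $\bar c_t=\int(c_t(a)-a)\,da$. We claim that
$$\int_{\mathbb T^2}\operatorname{Ar}(c(a))\,da=\operatorname{Ar}(\bar c). \tag{21}$$
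Differentiate both sides along a smooth contraction of the loop. Let $U$ and $U'$ be the divergence-free fields that generate the variation and the time evolution, and let $\bar U,\bar U'$ be their means. The two derivatives are $\iint\mu(U,U')$ and $\int_0^\pi\mu(\bar U,\bar U')\,dt$. They agree, because each field is a constant plus the skew gradient of a periodic function. Both sides of (21) vanish for the constant loop, so (21) holds.

The isoperimetric and Cauchy–Schwarz inequalities give $|\operatorname{Ar}(\Gamma)|\le\frac14\int_0^\pi|\dot\Gamma|^2dt$ for every closed plane curve $\Gamma$. Also, $\partial_t\bar c_t=\int\partial_t(Qc_t(a))\,da$, because $Q-\mathrm{id}$ is periodic and $c_t$ preserves area. By (21) and Jensen's inequality, the absolute value of (20) is therefore at most
$$\frac12\iint|\partial_t(Qc_t)|_{\rm Eucl}^2\ \le\ C_0\int_0^\pi\!\!\int_F|\zeta|^2 .$$
For the last inequality, note that $DQ$ vanishes outside the invariant set $F$. On $F$ the metric is flat and $u^\delta=u=\frac\beta2(1-\chi^2)\partial_\theta$. The flow of this field has derivative bounded uniformly for $|t|\le\pi$ and $\beta\le1$. Thus $C_0$ depends only on $\chi$.

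Require $C_0\beta\le\frac14$, and let $\delta\to0$. By (17) and (18),
$$\mathcal A(v)-\mathcal A(u)=\iint\big(\tfrac12|\zeta|^2+\hat m(\zeta)\big)\ \ge\ \frac12\iint\big(1-\hat\kappa|dX|^2\big)|\zeta|^2-\frac14\int_0^\pi\!\!\int_F|\zeta|^2 .$$
Since $dX=0$ on $F$, this estimate and (19) prove (1) with
$$W=\min\Big\{\tfrac1{12},\ \tfrac12\big(1-\hat\kappa|dX|^2\big)\Big\}.$$
By (16), $W>0$ off $o$. This completes the proof of the theorem. ∎

## References

1. V. I. Arnold, Sur la géométrie différentielle des groupes de Lie de dimension infinie et ses applications à l'hydrodynamique des fluides parfaits, *Ann. Inst. Fourier* 16 (1966), 319–361.
2. Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, *J. Amer. Math. Soc.* 2 (1989), 225–255.
3. Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles, *Nonlinearity* 12 (1999), 495–512.
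4. T. D. Drivas, P. Heslin and G. Misiołek, Distance geometry and a hydrodynamical Hopf–Rinow criterion, arXiv:2610.03926 (2026).
5. C. J. Earle and J. Eells, A fibre bundle description of Teichmüller theory, *J. Differential Geom.* 3 (1969), 19–43.
6. D. G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, *Ann. of Math.* 92 (1970), 102–163.
7. D. G. Ebin, G. Misiołek and S. C. Preston, Singularities of the exponential map on the volume-preserving diffeomorphism group, *Geom. Funct. Anal.* 16 (2006), 850–868.
8. Y. Eliashberg and T. Ratiu, The diameter of the symplectomorphism group is infinite, *Invent. Math.* 103 (1991), 327–340.
9. B. Khesin, G. Misiołek and A. Shnirelman, Geometric hydrodynamics in open problems, *Arch. Ration. Mech. Anal.* 247 (2023); arXiv:2205.01143.
10. J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965), 286–294.
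11. D. Mumford and P. W. Michor, On Euler's equation and 'EPDiff', *J. Geom. Mech.* 5 (2013), 319–344.
12. V. I. Oseledets, On a new way of writing the Navier–Stokes equation. The Hamiltonian formalism, *Russian Math. Surveys* 44 (1989), 210–211.
13. A. I. Shnirelman, On the geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid, *Mat. Sb.* 128 (1985), 82–109.
14. A. I. Shnirelman, Generalized fluid flows, their approximation and applications, *Geom. Funct. Anal.* 4 (1994), 586–620.
15. A. Weinstein, Symplectic manifolds and their Lagrangian submanifolds, *Adv. Math.* 6 (1971), 329–346.
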